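\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Prandtl's scaling law for the no-slip Navier--Stokes equation with tangential white-noise dispersion in two and three dimensions}
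\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Prandtl's theory predicts that a no-slip flow of viscosity $\nu$ stays at distance $\nu^{1/4}$ from the Euler flow in $L^2$, and that its energy dissipation is of order $\nu^{1/2}$. We prove both predictions for the Navier--Stokes equation in a two- or three-dimensional channel, perturbed by a fixed linear Stratonovich noise of arbitrarily small intensity $\alpha$. In two dimensions the noise is $\alpha\partial_x^3u\circ\mathrm dB$, with a single Brownian motion. The result holds almost surely, for every no-slip datum in $H^4$, for every Leray solution, and on every compact subinterval of the lifespan of the limiting stochastic Euler flow. The rates are sharp unless that flow does not slip. The noise conserves energy and does not change the linear instabilities of shear layers. Its effect is to decorrelate the small-scale Reynolds stress from the slip velocity. If $\alpha$ tends to zero with $\alpha^3\log(1/\nu)\to\infty$, the solutions converge to the deterministic Euler flow, on arbitrary time intervals in two dimensions.
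\end{abstract}

\noindent{\small\textbf{2020 Mathematics Subject Classification:} 35Q30, 35Q31, 60H15, 60H50, 76D10}

\noindent{\small\textbf{Keywords:} Boundary layer, convergence rate, white-noise dispersion, regularization by noise}

\tableofcontents

\section{Introduction}

We consider the Navier--Stokes (NS) equation with a tangential white-noise dispersion in the channel $D:=\T^{d-1}\times(0,1)$, where $d=2$ or $3$ and $\T:=\R/2\pi\Z$:
\begin{equation}\label{NS}
\begin{cases}
\mathrm du+(u\cdot\nabla u-\nu\Delta u+\nabla\pi)\dd t=\alpha\sum_{j=1}^nL_ju\circ\mathrm dB^j,\qquad (x,y)\in D,\\
\dive u=0,\qquad u|_{\partial D}=0,\qquad u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $u=(u^h,u^y)$ is split into its tangential and normal components, $\nu\in(0,1]$, $\alpha>0$, and $B$ is a standard Brownian motion in $\R^n$. The $L_j$ are skew-adjoint Fourier multipliers in $x$ which satisfy a non-resonance condition, see Assumption \ref{ass}. The model noises are
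\begin{equation}\label{models}
\alpha\,\partial_x^3u\circ\mathrm dB\quad(d=2),\qquad\qquad\alpha\sum_{j=1}^4(e_j\cdot\nabla_x)^5u\circ\mathrm dB^j\quad(d=3),
\end{equation}
where $e_1,\dots,e_4$ are $(1,0),(0,1),(1,1),(1,-1)$. They are independent of $\nu$ and do not enter the energy balance. The formal limit of \eqref{NS} as $\nu\to0$ is the Euler equation with the same noise:
\begin{equation}\label{E}
\begin{cases}
\mathrm dU+(U\cdot\nabla U+\nabla P)\dd t=\alpha\sum_{j=1}^nL_jU\circ\mathrm dB^j,\\
\dive U=0,\qquad U^y|_{\partial D}=0,\qquad U|_{t=0}=U_0.
\end{cases}
\end{equation}

According to Prandtl \cite{Pr}, the mismatch between the two boundary conditions is absorbed in a layer of thickness $\sqrt\nu$. For $u_0=U_0$ this leads to
\begin{equation}\label{law}
\sup_{t\le T}\|u-U\|_{L^2}\asymp\nu^{1/4},\qquad\nu\int_0^T\|\nabla u\|_{L^2}^2\dd t\asymp\nu^{1/2},
\end{equation}
which we call \emph{Prandtl's scaling law}. For $\alpha=0$ and general smooth data, it is a long-standing problem whether the two quantities in \eqref{law} even tend to zero. The known results fall into three groups.

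\begin{itemize}
\item Kato \cite{Ka} proved that convergence in $L^2$ is equivalent to the vanishing of the dissipation in a layer of thickness $\nu$. Temam and Wang \cite{TW,Wa} gave criteria which involve only tangential derivatives. These conditions have not been verified for general data.

\item The limit holds for a short time for analytic data \cite{SC}, for vorticity supported away from the wall \cite{Mae}, for data analytic near the wall \cite{KVW}, and for Gevrey perturbations of concave shear layers \cite{GMM}. Such results are hard to extend. Solutions of the Prandtl equation can blow up \cite{EE}, that equation is linearly ill-posed in Sobolev spaces \cite{GD}, and shear layers can be strongly unstable \cite{Gr}. The computations in \cite{NWKFS} indicate that the dissipation ceases to obey \eqref{law} after separation.

\item For general data, Vasseur and Yang \cite{VY1,VY2} bounded the limit of $\|u-U\|_{L^2}^2$ in terms of the cube of the maximal slip velocity of $U$. This bound does not vanish with $\nu$. Convergence is known when the small tangential scales are removed, either by a tangential viscosity much larger than the normal one \cite{Mas} or by truncation \cite{CW}.
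\end{itemize}

The stochastic literature follows the same pattern. Kato-type criteria are proved in \cite{Lu,WZ1} for additive noise and in \cite{GC} for transport-type noise. Goodair \cite{Go} recently obtained convergence for a vanishing transport noise under the anisotropy condition of \cite{Mas}. In these works the noise is an additional term to be controlled. The question we address is whether a fixed conservative noise can itself enforce \eqref{law}, for isotropic viscosity and data of finite regularity. We know of no earlier result of this kind.

Our first result, stated in Section \ref{MR1}, gives a positive answer. Almost surely, every Leray solution of \eqref{NS} and every smooth solution of \eqref{E} satisfy
\[
\sup_{t\le T}\|u-U\|_{L^2}^2+\nu\int_0^T\|\nabla u\|^2_{L^2}\dd t\le C\big(\sqrt\nu+\|u_0-U_0\|_{L^2}^2+A^3\big),
\]
with a random constant $C$ independent of $\nu$. Here $A$ is the size of the \emph{mean} slip of $U$, in place of the maximal slip in \cite{VY1,VY2}. For no-slip data the mean slip vanishes at all times, and \eqref{law} follows. Our second result, stated in Section \ref{MR2}, concerns small $\alpha$. It extends the law to any time interval on which the deterministic Euler flow is smooth, and it identifies that flow as the limit when $\alpha$ vanishes slowly with $\nu$.

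The starting point is the work of Wang and Zhao \cite{WZ2} on the stochastic Prandtl equation, which builds on \cite{GV,BNSW,RS}. They remove the noise $\alpha|\nabla_x|^au\dd B$ by a random tangential multiplier. The quadratic variation then produces a dissipation of twice the order of the noise, which compensates for the tangential derivative lost through the normal velocity. We use this idea with a skew multiplier. Write $im_j(k)$ for the symbol of $L_j$, and put $\theta_k(t):=\alpha m(k)\cdot B_t$. The noise rotates the $k$-th tangential mode by $e^{i\theta_k}$, so there is no gain in the energy. However, the interaction of the modes $p$, $q$ and $p+q$ carries the factor $Z:=e^{i(\theta_p+\theta_q-\theta_{p+q})}$, and
\begin{equation}\label{ito}
\mathrm dZ=-\frac{\alpha^2}{2}|\Omega|^2Z\dd t+i\alpha Z\,\Omega\cdot\mathrm dB,\qquad\Omega:=m(p)+m(q)-m(p+q).
\end{equation}
Thus the damping of double order survives in the trilinear terms. The only dangerous term in Kato's energy argument is trilinear: it is the work of the Reynolds stress $w^yw^h$, where $w:=u-U$, against the shear of a boundary corrector. In a layer of thickness $\delta\approx\|w\|^2_{L^2}$, this term loses one tangential derivative and no power of $\delta$.

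Three difficulties arise in turning this observation into a proof.

\begin{itemize}
\item To exploit the oscillation of $Z$ we need time regularity of the modes of $w$, and this depends on the Reynolds stress itself. We therefore estimate the stress at all nonzero frequencies at once. Its norm $\Lambda$ satisfies a sublinear inequality $\Lambda\le C(1+\Lambda^{1/2})$, so the noise need not be strong.

\item The noise gives nothing in the normal variable, and the pressure can be eliminated only with divergence-free test fields that vanish on the walls. We use a test norm with two conormal derivatives and one normal derivative, as in the spaces of \cite{WZ2}, but scaled to the thickness $\delta$. For this norm we prove an interpolation inequality which is uniform in $\delta$ and in the tangential frequency.

\item The layer may thicken in time. Our estimates are uniform for $\sqrt\nu\le\delta\le1$, so we can adjust $\delta$ to the current error. It follows that the error needs a time independent of $\nu$ in order to double.
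\end{itemize}

White-noise dispersion is a known regularizing mechanism for dispersive equations \cite{DT}. The pathwise use of oscillatory integrals together with Young integration comes from Catellier and Gubinelli \cite{CG} and from the theory of modulated dispersive equations \cite{ChG,CGLLO}. The corrector is that of Kato \cite{Ka}, and its mean part is treated as in Doering and Constantin \cite{DC}.

Section \ref{Pre} introduces the spaces and the noise, and Section \ref{MR} states the results. The Reynolds stress is estimated in Section \ref{AP}. The two main results are proved in Sections \ref{Fixed} and \ref{Weak}. The appendices contain the auxiliary estimates and the existence theory for \eqref{NS} and \eqref{E}.

\section{Preliminaries}\label{Pre}

\subsection{Functional framework and trilinear estimates}

We give $\T^{d-1}$ its normalized measure and write $f=\sum_{k\in\Z^{d-1}}f_k(y)e^{ik\cdot x}$. The symbols $\|\cdot\|$ and $\la f,g\ra=\int f\cdot\bar g$ refer to $L^2(D)$ or to $L^2(0,1)$, and a prime denotes $\partial_y$. Let
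\[
H:=\{f\in L^2(D;\R^d)\mid\dive f=0,\ f^y|_{\partial D}=0\},\qquad V:=H\cap H_0^1,
\]
and let $\Pi$ be the orthogonal projector onto $H$. The corresponding spaces of modes are
\[
H_k:=\{a\in L^2(0,1;\CC^d)\mid(a^y)'=-ik\cdot a^h,\ a^y(0)=a^y(1)=0\},\qquad V_k:=H_k\cap H_0^1.
\]
Put $\rho(y):=y(1-y)$. Every $a\in H_k$ satisfies
\begin{equation}\label{normal}
\|(a^y)'\|\le|k|\|a\|,\qquad|a^y|\lesssim|k|\rho^{1/2}\|a\|,\qquad|a^y|\lesssim|k|^{1/2}\|a\|.
\end{equation}
In particular $a^y=0$ when $k=0$. All implicit constants in this subsection are absolute.

\begin{defn}
Let $\delta\in(0,1]$ and $\mu:=\rho(\delta+\rho)$. The spaces $X\subset H^2_{\rm loc}(0,1)$ and $Y\subset H^1_{\rm loc}(0,1)$ are defined by the norms
\[
\|\varphi\|_X:=\|\varphi\|+\|(\delta+\rho)\varphi'\|+\|\mu\varphi''\|,\qquad
\|g\|_Y:=\delta^{1/2}\|g\|_{L^\infty}+\|g\|+\|\mu^{1/2}g'\|.
\]
For $k\ne0$ and $a\in H_k$, we set
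\[
\|a\|_*:=\sup\{|\la a,\varphi\ra|\mid\varphi\in V_k,\ \|\varphi\|_X\le1\}\le\|a\|.
\]
\end{defn}

We shall often use the bound
\begin{equation}\label{Xemb}
\delta^{1/2}\|\varphi'\|+\|\rho^{1/2}\varphi'\|+\|\varphi\|_{L^\infty}+\|\mu^{1/2}\varphi'\|_{L^\infty}\lesssim\delta^{-1/2}\|\varphi\|_X.
\end{equation}
For the first two terms it is immediate. For the last two, note that $|\mu'|\le2(\delta+\rho)$, so that $|\varphi|^2$ and $\mu|\varphi'|^2$ are bounded in $W^{1,1}(0,1)$ by $C\delta^{-1}\|\varphi\|_X^2$.

\begin{lemma}\label{interp}
For $k\neq0$, $a\in H_k$ and $\CC^{d-1}$-valued $g\in Y$,
\[
|\la a^h,g\ra|\lesssim\|g\|_Y\|a\|^{1/2}\|a\|_*^{1/2}.
\]
\end{lemma}

The Reynolds stress will be expressed through the form
\[
\TT(a,b,\varphi):=\int_0^1a^y\,b^h\cdot\overline{\varphi'}\dd y.
\]

\begin{lemma}\label{tri}
Let $a\in H_p$, $b\in H_q$, and let $\varphi$ be $\CC^{d-1}$-valued with $\|\varphi\|_X\le1$. Then
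\begin{equation}\label{tri1}
|\TT(a,b,\varphi)|\lesssim|p|\delta^{-1/2}\|a\|\|b\|.
\end{equation}
If $p,q\ne0$, then also
\begin{equation}\label{tri2}
|\TT(a,b,\varphi)|\lesssim|p|\delta^{-1/2}\min\big\{\|a\|\|b\|^{1/2}\|b\|_*^{1/2},\ \|b\|\|a\|^{1/2}\|a\|_*^{1/2}\big\}.
\end{equation}
\end{lemma}

Both lemmas are proved in Appendix \ref{Aux}. For the boundary correctors, we fix a real function $\eta\in C_c^\infty([0,\frac12))$ with $\eta(0)=0$ and $\eta'(0)=1$.

\subsection{Stochastic framework}

Let $m:\Z^{d-1}\to\R^n$ be odd and of polynomial growth, and let $L_j$ have the symbol $im_j(k)$. The flow of the noise is the random multiplier
\[
G_tf:=\sum_ke^{i\theta_k(t)}f_k(y)e^{ik\cdot x},\qquad\theta_k(t):=\alpha\,m(k)\cdot B_t.
\]
It preserves real functions, and it is unitary and strongly continuous in $t$ on every $H^s(D)$. It commutes with derivatives, with traces and with $\Pi$. Throughout, we write
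\[
\tilde f(t):=G_t^{-1}f(t).
\]

Probability enters only through the next lemma. It is contained in \cite{CG}, and we derive it from \eqref{ito} in Appendix \ref{Aux}.

\begin{lemma}\label{BM}
Let $T>0$ and $\kappa\in[\frac12,1)$. There is an almost surely finite random variable $K_0\ge1$ such that
\[
\Big|\int_s^te^{i\xi\cdot B_{t'}}\dd t'\Big|\le K_0|\xi|^{-\kappa}|t-s|^{1/2}\qquad\text{for all }\xi\in\R^n\setminus\{0\},\ 0\le s<t\le T.
\]
\end{lemma}

\subsection{Structure of the noise and the oscillation estimate}

Set $d_*:=(d+3)/4$.

\begin{assumption}\label{ass}
There are $r>\frac32d_*$, $c>0$ and $N_0\geq1$ such that
\[
|m(p)+m(q)-m(p+q)|\ge c\max(|p|,|q|)^r
\]
whenever $p$, $q$, $p+q$ are nonzero and $\max(|p|,|q|)\ge N_0$.
\end{assumption}

The threshold $\frac32d_*$ equals $\frac{15}8$ for $d=2$ and $\frac94$ for $d=3$. Let us check the examples \eqref{models}. If $p$, $q$, $p+q$ are nonzero, then $|p||q||p+q|\ge\frac12\max(|p|,|q|)^2$. For $d=2$, the identity $(p+q)^3-p^3-q^3=3pq(p+q)$ therefore gives $r=2$. For $d=3$, every vector $\xi$ satisfies $|e_j\cdot\xi|\ge|\xi|/3$ for all but at most one $j$. Hence one index $j$ works for $p$, $q$ and $p+q$ simultaneously. The identity
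\[
(a+b)^5-a^5-b^5=5ab(a+b)(a^2+ab+b^2),\qquad a=e_j\cdot p,\quad b=e_j\cdot q,
\]
then gives $r=4$.

We fix $\kappa\in[\frac12,1)$ such that $\beta:=\kappa r>\frac32d_*$. By Lemma \ref{BM}, and by the trivial bound when $\max(|p|,|q|)<N_0$,
\begin{equation}\label{osc}
\Big|\int_s^te^{i(\theta_p+\theta_q-\theta_{p+q})}\dd t'\Big|\le K\max(|p|,|q|)^{-\beta}|t-s|^{1/2}
\end{equation}
for all nonzero $p$, $q$, $p+q$ and $0\le s<t\le T$, where
\begin{equation}\label{K}
K:=C_{m,T}K_0(1+\alpha^{-1})\ge1.
\end{equation}

\section{Main results}\label{MR}

\subsection{Main result I: the scaling law for a fixed noise}\label{MR1}

We define solutions path by path.

\begin{defn}\label{sol}
Fix a continuous path $B$ with $B_0=0$.
\begin{enumerate}
\item A \emph{Leray solution} of \eqref{NS} with datum $u_0\in H$ is a function $u\in C_w([0,T];H)\cap L^2(0,T;V)$ such that, for all $t\le T$ and $\Phi\in V$,
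\begin{gather}
\la u(t),G_t\Phi\ra-\la u_0,\Phi\ra=\int_0^t\big(\la u,u\cdot\nabla G_{t'}\Phi\ra-\nu\la\nabla u,\nabla G_{t'}\Phi\ra\big)\dd t',\label{weak}\\
\frac12\|u(t)\|^2+\nu\int_0^t\|\nabla u\|^2\dd t'\le\frac12\|u_0\|^2.\label{energy}
\end{gather}
\item A \emph{smooth solution} of \eqref{E} is a function $U$ with $\tilde U\in L^\infty(0,T;H^4\cap H)\cap W^{1,\infty}(0,T;H^3)$, $U(0)=U_0$, and $G_t\partial_t\tilde U=-\Pi(U\cdot\nabla U)$.
\end{enumerate}
\end{defn}

For adapted processes, the It\^o product rule applied to $e^{-i\theta_k}\la u_k,\varphi\ra$ shows that \eqref{weak} is the usual weak form of \eqref{NS}. Our results therefore cover every martingale solution which satisfies \eqref{energy}, although adaptedness is never used. Leray solutions exist globally. For $U_0\in H^4\cap H$, a unique smooth solution exists up to a maximal time $T_*\ge c/\|U_0\|_{H^4}$, with $c$ independent of $\alpha$ and of the path. These facts are shown in Appendix \ref{Ex}.

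We denote the slip velocities and their means by
\[
S^j:=U^h|_{y=j},\qquad\bar S^j(t):=\int_{\T^{d-1}}S^j(t,x)\dd x,\qquad j=0,1.
\]
The following condition holds, in particular, when $U_0$ vanishes on $\partial D$:
\begin{equation}\label{slip}
S^0(0,\cdot)\text{ and }S^1(0,\cdot)\text{ are gradients of functions on }\T^{d-1}.
\end{equation}

\begin{theorem}\label{T1}{\rm(Stability, uniformly in the viscosity).}
Let Assumption \ref{ass} hold, and let $T>0$ and $M\ge1$. There is $C=C(m,T,M)$ such that the following holds on the event $\{K_0<\infty\}$ of probability one. Let $\alpha>0$, $\nu\in(0,1]$ and $T'\le T$. Let $U$ be a smooth solution of \eqref{E} on $[0,T']$ with $\sup_t\|U\|_{H^4}\le M$, and put $A:=\max_j\sup_{t\le T'}|\bar S^j(t)|$. Then every Leray solution $u$ of \eqref{NS} satisfies
\begin{equation}\label{main}
\sup_{t\le T'}\|u-U\|^2+\nu\int_0^{T'}\|\nabla u\|^2\dd t\le e^{CK_0^3(1+\alpha^{-3})}\big(\sqrt\nu+\|u_0-U_0\|^2+A^3\big).
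\end{equation}
If $U_0$ satisfies \eqref{slip}, then $A=0$.
\end{theorem}

\begin{coro}\label{C1}{\rm(Prandtl's scaling law).}
Let Assumption \ref{ass} hold, let $\alpha>0$, and let $U_0\in H^4\cap H$ satisfy \eqref{slip}. Almost surely, for every $T<T_*$ there is $C<\infty$ such that all Leray solutions $u^\nu$ with datum $U_0$ satisfy
\[
\sup_{t\le T}\|u^\nu-U\|\le C\nu^{1/4},\qquad\nu\int_0^T\|\nabla u^\nu\|^2\dd t\le C\nu^{1/2},\qquad0<\nu\le1.
\]
Unless $U$ vanishes on $[0,T]\times\partial D$, the reverse inequalities hold for small $\nu$, with another positive constant.
\end{coro}

\begin{remark}
The multiplier $G_t$ commutes with the NS equation linearized at any shear flow. Hence the noise changes neither the norms nor the growth rates of the linear perturbations of a shear layer, including the unstable modes used in \cite{Gr}. The proof does not stabilize the layer. It limits the energy which the layer can draw from the outer flow.
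\end{remark}

\begin{remark}
The path enters the proof of Theorem \ref{T1} only through \eqref{osc}. If $n=1$ and $B_t$ is replaced by $t$, then \eqref{osc} holds with $\beta=r/2$, compared with any $\beta<r$ for Brownian motion. So Corollary \ref{C1} also holds for the deterministic two-dimensional equation with right-hand side $\alpha\partial_x^5u$, for which $\beta=2>\frac{15}8$.
\end{remark}

\subsection{Main result II: weak noise and the deterministic Euler flow}\label{MR2}

Let $U^0\in C([0,T];H^5\cap H)$ solve the deterministic Euler equation with datum $U_0$. For $d=2$, such a solution exists for every $T$ and every $U_0\in H^5\cap H$, by the classical theory going back to \cite{Wo}.

\begin{theorem}\label{T2}{\rm(Long times and vanishing noise).}
Let Assumption \ref{ass} hold, and let $U_0$ satisfy \eqref{slip}. Almost surely, the following statements hold.
\begin{enumerate}
\item For all sufficiently small $\alpha>0$, the solution $U^\alpha$ of \eqref{E} has lifespan $T_*>T$, so Corollary \ref{C1} applies on $[0,T]$. Moreover, $U^\alpha\to U^0$ in $L^\infty(0,T;H^4)$ as $\alpha\to0$.
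\item Let $\alpha=\alpha(\nu)\to0$ with $\alpha^3\log(1/\nu)\to\infty$ as $\nu\to0$. Then any Leray solutions $u^\nu$ of \eqref{NS} with datum $U_0$ satisfy
\[
\sup_{t\le T}\|u^\nu-U^0\|\to0,\qquad\nu\int_0^T\|\nabla u^\nu\|^2\dd t\le\nu^{\frac12-o(1)}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The constant in \eqref{main} diverges as $\alpha\to0$, so the case $\alpha=0$ is not settled here. We prove the scaling \eqref{law} but not an asymptotic expansion inside the layer. The noises \eqref{models} are not derived from a physical model, and we do not claim that the threshold in Assumption \ref{ass} is optimal.
\end{remark}

\section{A priori estimates}\label{AP}

In this section and in Sections \ref{S51}--\ref{S53}, we fix a path satisfying \eqref{osc} and solutions $u$, $U$ as in Theorem \ref{T1}. Implicit constants depend only on $M$ and $\beta$. Since $H^4\subset C^2$, the function $U$ is bounded in $C^2$, and $|U^y|\lesssim\rho$.

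\subsection{The relative energy and the Reynolds stress}

Let $w:=u-U$ and
\[
\mathcal E(t):=\tfrac12\|u_0\|^2+\tfrac12\|U_0\|^2-\la u(t),U(t)\ra.
\]
This function is continuous, and $\mathcal E(0)=\frac12\|u_0-U_0\|^2$. By \eqref{energy} and the conservation of $\|U\|$,
\begin{equation}\label{Ew}
\tfrac12\|w(t)\|^2+\nu\int_0^t\|\nabla u\|^2\dd t'\le\mathcal E(t).
\end{equation}
We work on an interval $J=[t_0,t_1]\subset[0,T']$ and assume that
\begin{equation}\label{boot}
|J|\le1,\qquad\sqrt\nu\le\delta\le1,\qquad\sup_J\mathcal E\le\delta.
\end{equation}
The norms of Section \ref{Pre} are taken with this $\delta$. With $\DD:=1+(\nu/\delta)^{1/2}\|\nabla u\|$, we have
\begin{equation}\label{boot2}
\sup_J\sum_k\|w_k\|^2\le2\delta,\qquad\int_J\DD^2\dd t\le4.
\end{equation}
Since $\beta>\frac32d_*>d_*+\frac12$, we can fix $\gamma\in(\frac23,\frac34)$ and $\sigma\in(\frac12,1)$ such that
\begin{equation}\label{exps}
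2\beta(1-\gamma)>d_*,\qquad2\beta(1-\sigma)>d_*+\tfrac12.
\end{equation}

For $k\ne0$, the non-resonant part of the Reynolds stress is
\[
R_k(t,\varphi):=e^{-i\theta_k}\sum_{\substack{p+q=k\\p,q\ne0}}\TT(w_p,w_q,\varphi)=\sum_{\substack{p+q=k\\p,q\ne0}}e^{i(\theta_p+\theta_q-\theta_k)}\TT(\tilde w_p,\tilde w_q,\varphi).
\]
We measure it by
\[
\Lambda:=\sup\Big\{\delta^{-1/2}|I|^{-\gamma}\Big|\int_IR_k(t,\varphi)\dd t\Big|\ :\ k\ne0,\ I\subset J\text{ an interval},\ \|\varphi\|_X\le1\Big\}.
\]
For $\|\varphi\|_X\le1$, the last bound in \eqref{normal} gives
\[
\sum_{p+q=k}|\TT(w_p,w_q,\varphi)|\lesssim\delta^{-1}\|\nabla w\|^{1/2}\|w\|^{3/2}\in L^4(J),
\]
uniformly in $k$. Thus the series converges absolutely in $L^1(J)$, and $\Lambda<\infty$ because $\gamma<\frac34$.

\subsection{Uniform estimate of the Reynolds stress}

The purpose of this subsection is a bound on $\Lambda$ which is independent of $\nu$ and $\delta$.

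\begin{prop}\label{stress}
If \eqref{boot} holds, then $\Lambda\lesssim K^2$.
\end{prop}

We need two lemmas.

\begin{lemma}\label{time}{\rm(Time regularity of the nonzero modes).}
If \eqref{boot} holds, then for $k\ne0$ and $s<t$ in $J$,
\[
\|\tilde w_k(t)-\tilde w_k(s)\|_*\lesssim\delta^{1/2}\Big(|k|\int_s^t\DD\dd t'+\Lambda|t-s|^\gamma\Big).
\]
\end{lemma}

\begin{proof}
Let $\varphi\in V_k$ with $\|\varphi\|_X\le1$, and put $\Phi:=\varphi e^{ik\cdot x}$. The identity \eqref{weak} extends to complex test fields, and $U$ satisfies it with $\nu=0$. Subtracting, we get
\[
\la\tilde w_k(t)-\tilde w_k(s),\varphi\ra=\int_s^te^{-i\theta_k}\big(\la w,w\cdot\nabla\Phi\ra+\la w,U\cdot\nabla\Phi\ra-\la w\cdot\nabla U,\Phi\ra-\nu\la\nabla u,\nabla\Phi\ra\big)\dd t'.
\]
We have $\|U\cdot\nabla\Phi\|\lesssim|k|\|\varphi\|+\|\rho\varphi'\|\lesssim|k|$. So the second and third terms of the integrand are $O(|k|\delta^{1/2})$. Since $\sqrt\nu\le\delta\le1$, the fourth is at most
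\[
\nu\|\nabla u\|(|k|+\delta^{-1})\le2|k|\nu^{1/2}\|\nabla u\|\le2|k|\delta^{1/2}\DD.
\]

It remains to treat the first term. By \eqref{Xemb}, the entries $\nabla_x\Phi$ and $\partial_y\Phi^y=-ik\cdot\Phi^h$ are bounded by $C|k|\delta^{-1/2}$, so they contribute $O(|k|\delta^{1/2})$. The entry $\partial_y\Phi^h$ contributes
\[
e^{-i\theta_k}\sum_{p+q=k}\TT(w_p,w_q,\varphi^h)=R_k(t',\varphi^h)+e^{-i\theta_k}\TT(w_k,w_0,\varphi^h).
\]
Here $w_0$ is the zero mode of $w$, and we used $w_0^y=0$. The last term is $O(|k|\delta^{1/2})$ by \eqref{tri1}. The integral of $R_k$ is at most $\delta^{1/2}\Lambda|t-s|^\gamma$ by definition.
\end{proof}

\begin{lemma}\label{young}{\rm(A Young-type inequality).}
Let $F\in L^1(I)$ and $Z\in L^\infty(I)$. Suppose that $|\int_{I'}Z|\le\varpi(|I'|)$ for all intervals $I'\subset I$, where $\varpi$ is non-decreasing. With $h_j:=2^{-j}|I|$,
\[
\Big|\int_IFZ\dd t\Big|\le\frac{\varpi(|I|)}{|I|}\int_I|F|\dd t+2\sum_{j\ge0}\frac{\varpi(h_j)}{h_j^2}\iint_{\substack{s,t\in I\\|t-s|\le h_j}}|F(t)-F(s)|\dd s\dd t.
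\]
\end{lemma}

\begin{proof}
Let $F_j$ be obtained by averaging $F$ over the dyadic subintervals of length $h_j$. Then $F=F_0+\sum_j(F_{j+1}-F_j)$ in $L^1$. On each half $I'$ of such a subinterval $I''$, the function $F_{j+1}-F_j$ is a constant of modulus at most $2h_j^{-2}\int_{I'}\int_{I''}|F(t)-F(s)|$. Multiplying by $Z$, integrating and summing gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stress}]
Fix $k\ne0$, $I\subset J$ and $\varphi$ with $\|\varphi\|_X\le1$. Put $F_{p,q}:=\TT(\tilde w_p,\tilde w_q,\varphi)$. For dyadic $N\ge1$, let $\mathcal A_N$ be the set of pairs $(p,q)$ of nonzero frequencies with $p+q=k$ and $N\le\max(|p|,|q|)<2N$. It has $O(N^{d-1})$ elements.

\medskip\noindent\textbf{Step I. The amplitudes.}
By \eqref{tri1}, \eqref{boot2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{F0}
\sum_{\mathcal A_N}|F_{p,q}(t)|\lesssim N\delta^{1/2}.
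\end{equation}
For $s<t$, set $z_p:=\tilde w_p(t)-\tilde w_p(s)$, so that
\[
F_{p,q}(t)-F_{p,q}(s)=\TT(z_p,\tilde w_q(t),\varphi)+\TT(\tilde w_p(s),z_q,\varphi).
\]
We apply \eqref{tri2} with the weak norm on $z_p$ in the first term and on $z_q$ in the second, and we bound these weak norms by Lemma \ref{time}. The H\"older inequality gives
\[
\sum_{\mathcal A_N}\big(\|z_p\|^{1/2}\|\tilde w_q(t)\|+\|\tilde w_p(s)\|\|z_q\|^{1/2}\big)\lesssim N^{\frac{d-1}4}\delta^{3/4}.
\]
Since $d_*=1+\frac{d-1}4$, we obtain
\[
\sum_{\mathcal A_N}|F_{p,q}(t)-F_{p,q}(s)|\lesssim\delta^{1/2}N^{d_*}\Big(N^{1/2}\Big(\int_s^t\DD\Big)^{1/2}+\Lambda^{1/2}|t-s|^{\gamma/2}\Big).
\]
The set $\{(s,t)\in I^2:|t-s|\le h\}$ has measure at most $2h|I|$. The integral of $|\int_s^t\DD|$ over this set is at most $h^2\int_I\DD\le2h^2|I|^{1/2}$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{F1}
\sum_{\mathcal A_N}\iint_{\substack{s,t\in I\\|t-s|\le h}}|F_{p,q}(t)-F_{p,q}(s)|\lesssim\delta^{1/2}N^{d_*}\big(N^{1/2}h^{3/2}|I|^{3/4}+\Lambda^{1/2}h^{1+\gamma/2}|I|\big).
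\end{equation}

\noindent\textbf{Step II. The phases.}
By \eqref{osc}, for $(p,q)\in\mathcal A_N$ the function $Z=e^{i(\theta_p+\theta_q-\theta_k)}$ satisfies the hypothesis of Lemma \ref{young} with $\varpi(h):=\min\{h,KN^{-\beta}h^{1/2}\}$. As $K\ge1$, interpolation gives
\begin{equation}\label{varpi}
\varpi(h)\le Kh^aN^{-2\beta(1-a)}\qquad\text{for every }a\in[\tfrac12,1].
\end{equation}
We apply Lemma \ref{young} to each pair and sum over $\mathcal A_N$. We use \eqref{varpi} with $a=\sigma$ for the first term in \eqref{F1}, and with $a=\gamma$ for the second term and for \eqref{F0}. This yields
\begin{align*}
\frac1{K\delta^{1/2}}\sum_{\mathcal A_N}\Big|\int_Ie^{i(\theta_p+\theta_q-\theta_k)}F_{p,q}\dd t\Big|
&\lesssim N^{1-2\beta(1-\gamma)}|I|^\gamma+N^{d_*+\frac12-2\beta(1-\sigma)}|I|^{\frac34}\sum_jh_j^{\sigma-\frac12}\\
&\quad+\Lambda^{1/2}N^{d_*-2\beta(1-\gamma)}|I|\sum_jh_j^{\frac{3\gamma}2-1}.
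\end{align*}

\noindent\textbf{Step III. Conclusion.}
Both series in $j$ converge, since $\sigma>\frac12$ and $\gamma>\frac23$. The resulting powers of $|I|$ are $\gamma$, $\sigma+\frac14$ and $\frac{3\gamma}2$, and each is at least $\gamma$. All three powers of $N$ are negative by \eqref{exps}. We sum over $N$ and take the supremum over $k$, $I$ and $\varphi$ to get $\Lambda\lesssim K(1+\Lambda^{1/2})$. Since $\Lambda$ is finite, it follows that $\Lambda\lesssim K^2$.
\end{proof}

\section{The scaling law for the problem with a fixed noise}\label{Fixed}

\subsection{Propagation of the zero mean slip}\label{S51}

Proposition \ref{stress} does not control the stress at $k=0$. This mode is paired only with the mean slip.

\begin{lemma}\label{mean}
If \eqref{slip} holds, then $\bar S^0=\bar S^1=0$ on $[0,T']$.
\end{lemma}

\begin{proof}
Let $S=S^j$. Since $U^y=0$ on the wall, the tangential trace of the Euler equation is
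\[
G_t\partial_t\tilde S+S\cdot\nabla_xS+\nabla_xP=0,
\]
with $P$ periodic in $x$. We claim that $S\cdot\nabla_xS=\frac12\nabla_x|S|^2$. This is clear for $d=2$. For $d=3$, the curl $\omega:=\partial_{x_1}S_2-\partial_{x_2}S_1$ satisfies $G_t\partial_t\tilde\omega+\nabla_x\cdot(S\omega)=0$. Since $G_t$ is unitary,
\[
\frac{\mathrm d}{\mathrm dt}\|\omega\|^2_{L^2_x}=-\int_{\T^2}\omega^2\,\nabla_x\cdot S\dd x\lesssim\|\omega\|_{L^2_x}^2.
\]
By \eqref{slip} we have $\omega(0)=0$. So $\omega=0$, which proves the claim. We now average the trace equation in $x$ and use $\theta_0=0$. This shows that $\bar S^j$ is constant in time, and it vanishes initially by \eqref{slip}.
\end{proof}

\subsection{Growth of the relative energy}

\begin{prop}\label{growth}
There is $c=c(M,\beta)\in(0,1]$ with the following property. If \eqref{boot} holds, $A^3\le\delta$ and $|J|\le\tau:=cK^{-3}$, then $\mathcal E(t_1)-\mathcal E(t_0)\le\delta/3$.
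\end{prop}

\begin{proof}
\textbf{Step I. The corrector.}
Let $\vartheta\in(0,1]$ be a constant to be fixed. Put $l:=\vartheta\delta$ and $l_0:=\vartheta\min(\delta,\nu/A)$, with $l_0=l$ if $A=0$. Define $\Psi:=\Psi_\sharp+\Psi_\flat$ by
\begin{align*}
\Psi_\sharp^h&:=(S^0-\bar S^0)\eta'\big(\tfrac yl\big)+(S^1-\bar S^1)\eta'\big(\tfrac{1-y}l\big),&
\Psi_\flat^h&:=\bar S^0\eta'\big(\tfrac y{l_0}\big)+\bar S^1\eta'\big(\tfrac{1-y}{l_0}\big),\\
\Psi_\sharp^y&:=-l(\nabla_x\cdot S^0)\eta\big(\tfrac yl\big)+l(\nabla_x\cdot S^1)\eta\big(\tfrac{1-y}l\big),&
\Psi_\flat^y&:=0.
\end{align*}
Then $U-\Psi\in V$, and $\tilde\Psi$ is given by the same formulas with $\tilde S^j$ in place of $S^j$. By the trace theorem,
\begin{equation}\label{traces}
\|\tilde S^j\|_{H^{7/2}(\T^{d-1})}+\|\partial_t\tilde S^j\|_{H^{5/2}(\T^{d-1})}\lesssim1.
\end{equation}
In particular $\tilde U-\tilde\Psi\in W^{1,\infty}(J;V)$. The corrector is supported in the layer $\mathcal O:=\{\min(y,1-y)<l/2\}$, and $\|u\|_{L^2(\mathcal O)}\lesssim\delta^{1/2}$ by \eqref{boot2}.

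By \eqref{weak}, $\tilde u\in W^{1,1}(J;V')$, so we may test the equation with $\tilde U-\tilde\Psi$. We also have $\la u,u\cdot\nabla U\ra-\la u,U\cdot\nabla U\ra=\la w,w\cdot\nabla U\ra$. Together these give
\begin{equation}\label{incr}
\mathcal E(t_1)-\mathcal E(t_0)=I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&:=-\la u,\Psi\ra\Big|_{t_0}^{t_1}+\int_J\la u,u\cdot\nabla\Psi_\flat\ra\dd t,\\
I_2&:=\int_J\big(-\la w,w\cdot\nabla U\ra+\la u,G_t\partial_t\tilde\Psi\ra+\nu\la\nabla u,\nabla(U-\Psi)\ra\big)\dd t,\\
I_3&:=\int_J\la u,u\cdot\nabla\Psi_\sharp\ra\dd t.
\end{align*}

\noindent\textbf{Step II. Estimates of $I_1$ and $I_2$.}
With constants independent of $\vartheta$,
\[
|\la u,\Psi\ra|\le\|w\|\|\Psi\|+\|U\|_{L^\infty}\|\Psi\|_{L^1}\lesssim\vartheta^{1/2}\delta.
\]
The gradient of $\Psi_\flat$ is $O(A/l_0)$, and it is supported within distance $l_0$ of the walls. Since $u$ vanishes on the walls, the Poincar\'e inequality gives
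\[
\int_J|\la u,u\cdot\nabla\Psi_\flat\ra|\dd t\lesssim Al_0\int_J\|\nabla u\|^2\dd t\le\vartheta\delta.
\]
We fix $\vartheta=\vartheta(M)$ so that $|I_1|\le\delta/4$. From now on, constants may depend on $\vartheta$.

By \eqref{traces}, $\|G_t\partial_t\tilde\Psi\|\lesssim\delta^{1/2}$, and this function is supported in $\mathcal O$. Moreover,
\[
\nu^{1/2}\|\nabla(U-\Psi)\|\lesssim\nu^{1/2}\big(\delta^{-1/2}+Al_0^{-1/2}\big)\lesssim\nu^{1/2}\delta^{-1/2}+A^{3/2}\lesssim\delta^{1/2}.
\]
Together with \eqref{boot2}, this yields $|I_2|\lesssim\delta|J|^{1/2}$.

\medskip\noindent\textbf{Step III. Estimate of $I_3$.}
The functions $\nabla_x\Psi_\sharp$, $\partial_y\Psi_\sharp^y$ and $U^y\partial_y\Psi_\sharp^h$ are bounded and supported in $\mathcal O$. Hence
\begin{equation}\label{split}
\la u,u\cdot\nabla\Psi_\sharp\ra=\int_Dw^yU^h\cdot\partial_y\Psi_\sharp^h+\int_Dw^yw^h\cdot\partial_y\Psi_\sharp^h+O(\delta).
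\end{equation}
In the first integral, near $y=0$, we write $w^y=-\nabla_x\cdot\int_0^yw^h$ and integrate by parts in $x$. We have
\[
\sup_{y\le l}\Big\|\int_0^yw^h\Big\|_{L^2_x}\le l^{1/2}\|w\|\lesssim\delta,\qquad\int_0^{l/2}\|\nabla_x(U^h\cdot\partial_y\Psi_\sharp^h)\|_{L^2_x}\dd y\lesssim1.
\]
The other wall is treated in the same way. So the first integral is $O(\delta)$.

For the second integral, let $\varphi_\iota$ run through the $2(d-1)$ products of $\eta'(y/l)$ or $\eta'((1-y)/l)$ with a coordinate vector of $\R^{d-1}$. Then $\|\varphi_\iota\|_X\lesssim\delta^{1/2}$, and
\[
\Psi_\sharp^h=\sum_\iota\sum_{k\ne0}c_{k,\iota}(t)e^{i\theta_k(t)}\varphi_\iota(y)e^{ik\cdot x},
\]
where the $c_{k,\iota}$ are the Fourier coefficients of the components of $\tilde S^j$. By \eqref{traces} and $d-1\le2$,
\begin{equation}\label{coef}
\sum_{k,\iota}\big(|k||c_{k,\iota}|+|\partial_tc_{k,\iota}|\big)\lesssim1.
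\end{equation}
The second integral in \eqref{split} equals
\[
\sum_\iota\sum_{k\ne0}\overline{c_{k,\iota}}\,\big(R_k(t,\varphi_\iota)+e^{-i\theta_k}\TT(w_k,w_0,\varphi_\iota)\big).
\]
By \eqref{tri1}, $|\TT(w_k,w_0,\varphi_\iota)|\lesssim|k|\delta$, so these terms sum to $O(\delta)$. For the other terms, we integrate by parts in time and apply Proposition \ref{stress}:
\[
\Big|\int_J\overline{c_{k,\iota}}\,R_k(t,\varphi_\iota)\dd t\Big|\lesssim K^2\delta|J|^\gamma\Big(|c_{k,\iota}(t_1)|+\int_J|\partial_tc_{k,\iota}|\dd t\Big).
\]
Summing with \eqref{coef}, we find $|I_3|\lesssim\delta|J|+K^2\delta|J|^\gamma$.

Since $\gamma>\frac23$, the identity \eqref{incr} now gives
\[
\mathcal E(t_1)-\mathcal E(t_0)\le\frac\delta4+C\delta\big(|J|^{1/2}+K^2|J|^{2/3}\big).
\]
For $|J|\le cK^{-3}$ with $c$ small, the right-hand side is at most $\delta/3$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S53}

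Put $\delta_j:=2^j(\sqrt\nu+A^3+\mathcal E(0))$ for $j\ge0$. Let $T_j$ be the first time in $[0,T']$ at which $\mathcal E=\delta_j$, with $T_j:=\infty$ if there is none. Suppose that $\delta_{j+1}\le1$ and $T_{j+1}<\infty$. On $J=[T_j,T_{j+1}]$ we have $\mathcal E\le\delta_{j+1}$, and $\mathcal E$ increases by $\delta_{j+1}/2$. Proposition \ref{growth} with $\delta=\delta_{j+1}$ therefore forces
\[
T_{j+1}-T_j>\tau.
\]

Let $j_*:=\lfloor T/\tau\rfloor+1$. If $\delta_{j_*}\le1$, it follows that $T_{j_*}=\infty$, so $\mathcal E\le\delta_{j_*}$ on $[0,T']$. If $\delta_{j_*}>1$, then \eqref{energy} gives directly
\[
\mathcal E\le\tfrac12(\|u_0\|+\|U_0\|)^2\le2\mathcal E(0)+4M^2\lesssim\delta_{j_*}.
\]
In both cases,
\[
\sup_{[0,T']}\mathcal E\lesssim2^{TK^3/c}\big(\sqrt\nu+A^3+\mathcal E(0)\big).
\]
In view of \eqref{Ew} and \eqref{K}, this proves \eqref{main}. The last assertion of the theorem is Lemma \ref{mean}. \qed

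\subsection{Proof of Corollary \ref{C1}}

We work on the event where $K_0<\infty$ for every integer time horizon. The upper bounds then follow from Theorem \ref{T1}. For the lower bounds, set
\[
a_\nu:=\sup_{t\le T}\|u^\nu-U\|,\qquad b_\nu:=\|\nabla u^\nu\|_{L^2((0,T)\times D)}.
\]
We have $u^\nu-U=-U$ on $\partial D$. The trace inequality $\|f\|_{L^2(\partial D)}^2\le C\|f\|\|f\|_{H^1}$ thus gives
\[
0<\int_0^T\|U\|_{L^2(\partial D)}^2\dd t\le Ca_\nu(1+b_\nu),
\]
with $C$ independent of $\nu$. Since $b_\nu\le C\nu^{-1/4}$, we get $a_\nu\ge c\nu^{1/4}$. Since $a_\nu\le C\nu^{1/4}$, we get $\nu b_\nu^2\ge c\nu^{1/2}$ for small $\nu$. \qed

\section{Convergence to the deterministic Euler flow for the problem with weak noise}\label{Weak}

\begin{proof}[Proof of Theorem \ref{T2}]
\textbf{Step I. The Euler flow for small $\alpha$.}
We use the operator $\NN$ and Lemma \ref{KL} from Appendix \ref{Ex}. We look for a solution of \eqref{Eext} in the form $\tilde U^\alpha=U^0+f$, where
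\[
\partial_tf+\mathcal F(t,f)=0,\qquad f(0)=0,\qquad\mathcal F(t,f):=G_t^{-1}\NN(G_tU^0+G_tf)-\NN(U^0).
\]
As $\alpha\to0$, the operators $G_t^{\pm1}$ converge to the identity, uniformly for $t\le T$ and on compact subsets of $H^4$ or $H^5$. The map $\NN:H^5\to H^4$ is Lipschitz on bounded sets. Consequently
\[
\epsilon_\alpha:=\sup_{t\le T}\|\mathcal F(t,0)\|_{H^4}\to0.
\]
By \eqref{Nest} with $g=G_tU^0$ and $z=G_tf$, every $f\in H^5$ satisfies
\[
\la f,\mathcal F(t,f)\ra_{H^4}\ge-C\big(\|f\|_{H^4}^3+\|f\|_{H^4}^2\big)-\epsilon_\alpha^2,
\]
where $C$ depends only on $U^0$. For small $\alpha$, the solution of
\[
\dot R=2C(R^{3/2}+R)+2\epsilon_\alpha^2,\qquad R(0)=0,
\]
exists on $[0,T]$, and it tends to zero uniformly as $\alpha\to0$. Lemma \ref{KL} gives a solution $f$ on $[0,T]$ with $\|f\|_{H^4}^2\le R$. Thus $U^\alpha=G_t(U^0+f)$ is the smooth solution of \eqref{E} on $[0,T]$, and it continues beyond $T$ by local existence. This proves the first assertion.

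\medskip\noindent\textbf{Step II. The joint limit.}
For small $\alpha$, Theorem \ref{T1} applies to $U^\alpha$ with $M:=1+\sup_t\|U^0\|_{H^4}$ and $A=0$. If $\alpha^{-3}=o(\log(1/\nu))$, the right-hand side of \eqref{main} is $\nu^{1/2-o(1)}$. Together with $U^\alpha\to U^0$, this proves the second assertion.
\end{proof}

\appendix

\section{Proof of auxiliary estimates}\label{Aux}

\subsection{Proof of Lemma \ref{interp}}

Let $\|g\|_Y=1$. For each $\epsilon\in(0,1]$, we construct $\varphi\in V_k$ with
\begin{equation}\label{goal}
|\la a^h,g\ra-\la a,\varphi\ra|\lesssim\epsilon\|a\|,\qquad\|\varphi\|_X\lesssim\epsilon^{-1}.
\end{equation}
Then $|\la a^h,g\ra|\lesssim\epsilon\|a\|+\epsilon^{-1}\|a\|_*$. Since $\|a\|_*\le\|a\|$, the lemma follows by optimizing in $\epsilon$. Put $\ell:=\delta\epsilon^2$.

\medskip\noindent\textbf{Step I. Smoothing.}
Let $g_1$ minimize $\|h-g\|^2+\epsilon^2\|\mu^{1/2}h'\|^2$ over the Hilbert space $\{h\in L^2\cap H^1_{\rm loc}:\mu^{1/2}h'\in L^2\}$. Comparison with $h=g$ gives $\|g_1-g\|\le\epsilon$. Testing the Euler--Lagrange equation with functions in $C^1([0,1])$, we find
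\[
\epsilon^2\mu g_1'=F,\qquad F(y):=\int_0^y(g_1-g),\qquad F(1)=0.
\]
The Hardy inequality gives $\|F/\rho\|\lesssim\|F'\|\le\epsilon$, that is, $\|(\delta+\rho)g_1'\|\lesssim\epsilon^{-1}$. Since $\mu g_1''=\epsilon^{-2}F'-\mu'g_1'$, we get $\|g_1\|_X\lesssim\epsilon^{-1}$. Averaging over intervals of length $\ell$, we also obtain
\[
\|g_1\|_{L^\infty}\le\|g\|_{L^\infty}+\ell^{-1/2}\|g_1-g\|+\ell^{1/2}\|g_1'\|\lesssim\delta^{-1/2}.
\]

\noindent\textbf{Step II. Cut-off.}
Let $g_2:=\chi(\rho/\ell)g_1$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The set $\{\rho\le2\ell\}$ has measure $O(\ell)$, and on it $\delta+\rho\le3\delta$ and $\mu\le6\delta\ell$. So the terms of $\|g_2\|_X$ in which the cut-off is differentiated are bounded by $C(\delta\ell^{-1/2}\|g_1\|_{L^\infty}+\delta\|g_1'\|)$. Therefore
\begin{equation}\label{g2}
\|g_2-g\|\lesssim\epsilon,\qquad\|g_2\|_X\lesssim\epsilon^{-1},\qquad\|g_2\|_{L^\infty}\lesssim\delta^{-1/2}.
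\end{equation}
Moreover, $g_2\in H^2$ has compact support in $(0,1)$.

\medskip\noindent\textbf{Step III. Projection.}
Put $\lambda:=|k|\ge1$ and $f:=i\lambda^{-1}k\cdot g_2$. Let $Q$ solve
\[
Q''-\lambda^2Q=\lambda f,\qquad Q'(0)=Q'(1)=0.
\]
Then $\psi:=(g_2-ikQ,-Q')$ belongs to $H_k$. Since $a\in H_k$ is orthogonal to $(ikQ,Q')$, we have $\la a,\psi\ra=\la a^h,g_2\ra$. Next,
\[
Q(0)=-\int_0^1\frac{\cosh(\lambda(1-y))}{\sinh\lambda}f(y)\dd y.
\]
The kernel is $O(e^{-\lambda y})$, and $|f(y)|\le y^{1/2}\|f'\|$. Hence
\begin{equation}\label{c0}
c_0:=\lambda|Q(0)|\lesssim\min\big\{\|g_2\|_{L^\infty},\ \lambda^{1/2}\|g_2\|,\ \lambda^{-1/2}\|g_2'\|\big\}.
\end{equation}

The function $z:=Q'-\lambda Q\in H^3$ satisfies $z'=\lambda(f-z)$, with $|z(0)|=c_0$ and $|z'(0)|=\lambda c_0$. By the Young convolution inequality, any $\zeta\in H^1$ with $\zeta'+\lambda\zeta=\lambda h$ obeys
\[
\|\zeta\|\le\|h\|+\lambda^{-1/2}|\zeta(0)|.
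\]
We apply this to the following five pairs, from left to right:
\[
\begin{array}{c|ccccc}
\zeta&z&z'&\rho z'&\rho z''&\rho^2z''\\\hline
h&f&f'&\rho f'+\rho'(f-z)&\rho f''+\rho'(f'-z')&\rho^2f''+2\rho\rho'(f'-z')
\end{array}
\]
The last three functions $\zeta$ vanish at $y=0$. Using \eqref{c0} for the first two, we get
\begin{align*}
\|z\|+\|\rho z'\|+\|\rho^2z''\|&\lesssim\|g_2\|+\|\rho g_2'\|+\|\rho^2g_2''\|,\\
\|z'\|+\|\rho z''\|&\lesssim\|g_2'\|+\|\rho g_2''\|.
\end{align*}
Adding $\delta$ times the second line to the first gives $\|z\|_X\lesssim\|g_2\|_X$. The reflection $y\mapsto1-y$ gives the same bound for $Q'+\lambda Q$. Hence $\|\psi\|_X\lesssim\epsilon^{-1}$.

\medskip\noindent\textbf{Step IV. Removal of the traces.}
We have $\psi(0)=(\mathbf c,0)$ with $|\mathbf c|=c_0$. Let $l:=\min(\ell,\lambda^{-1})$ and
\[
\psi_0:=\big(\mathbf c\,\eta'(y/l),\ -i(k\cdot\mathbf c)\,l\,\eta(y/l)\big).
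\]
This field satisfies $(\psi_0^y)'=-ik\cdot\psi_0^h$, agrees with $\psi$ at $y=0$, and vanishes for $y\ge\frac12$. Since $\lambda l\le1$ and $l\le\delta$,
\[
\|\psi_0\|\lesssim c_0l^{1/2}\lesssim\delta^{-1/2}\ell^{1/2}=\epsilon,\qquad\|\psi_0\|_X\lesssim c_0\delta l^{-1/2}.
\]
If $l=\ell$, the first bound in \eqref{c0} and \eqref{g2} give $c_0\delta l^{-1/2}\lesssim\epsilon^{-1}$. If $l=\lambda^{-1}$, the third bound in \eqref{c0} gives $c_0\delta l^{-1/2}\lesssim\delta\|g_2'\|\lesssim\epsilon^{-1}$. We construct $\psi_1$ at $y=1$ in the same way. Then $\varphi:=\psi-\psi_0-\psi_1$ belongs to $V_k$ and satisfies \eqref{goal}. \qed

\subsection{Proof of Lemma \ref{tri}}

Let $g:=a^y\overline{\varphi'}$, so that $\TT(a,b,\varphi)=\int b^h\cdot g$. By \eqref{normal} and $\delta\rho\le\mu$,
\begin{align*}
\|g\|&\lesssim|p|\|a\|\,\|\rho^{1/2}\varphi'\|,\\
\delta^{1/2}\|g\|_{L^\infty}&\lesssim|p|\|a\|\,\|\mu^{1/2}\varphi'\|_{L^\infty},\\
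\|\mu^{1/2}g'\|&\lesssim|p|\|a\|\big(\|\mu^{1/2}\varphi'\|_{L^\infty}+\delta^{-1/2}\|\mu\varphi''\|\big).
\end{align*}
Thus \eqref{Xemb} gives $\|g\|_Y\lesssim|p|\delta^{-1/2}\|a\|$. This proves \eqref{tri1}. With Lemma \ref{interp} applied to $b$, it also proves the first bound in \eqref{tri2}.

For the second bound, let $F:=b^h\cdot\overline{\varphi'}$ and $h(y):=\int_{1/2}^yF$. An integration by parts gives $\TT(a,b,\varphi)=i\int a^h\cdot(ph)$. We have
\[
\|h\|_{L^\infty}\le\|b\|\|\varphi'\|,\qquad\|\mu^{1/2}h'\|\le\|b\|\|\mu^{1/2}\varphi'\|_{L^\infty}.
\]
By the Minkowski inequality, also $\|h\|\lesssim\int\rho^{1/2}|F|\le\|b\|\|\rho^{1/2}\varphi'\|$. So $\|ph\|_Y\lesssim|p|\delta^{-1/2}\|b\|$ by \eqref{Xemb}, and Lemma \ref{interp} applied to $a$ concludes the proof. \qed

\subsection{Proof of Lemma \ref{BM}}

Denote the integral by $\mathcal I(s,t,\xi)$. As in \eqref{ito}, the It\^o formula gives
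\[
\frac{|\xi|^2}2\mathcal I(s,t,\xi)=e^{i\xi\cdot B_s}-e^{i\xi\cdot B_t}+i\int_s^te^{i\xi\cdot B}\,\xi\cdot\mathrm dB.
\]
The real and imaginary parts of the stochastic integral have quadratic variation at most $|\xi|^2(t-s)$. So its modulus exceeds $R|\xi||t-s|^{1/2}$ with probability at most $4e^{-R^2/4}$.

For dyadic $N$, we take $R=N^{1-\kappa}$ and let $(s,t,\xi)$ range over a grid of mesh $N^{-3}$ with $N/2\le|\xi|\le4N$. The grid has polynomially many points. By the Borel--Cantelli lemma, almost surely for all large $N$,
\[
|\mathcal I(s,t,\xi)|\le C\big(N^{-2}+N^{-\kappa}|t-s|^{1/2}\big)
\]
on the grid. The function $\mathcal I$ is Lipschitz in each variable, with constant $1+T\sup_{[0,T]}|B|$. Since $\kappa\ge\frac12$, the same bound holds for all $s<t$ and $N\le|\xi|\le2N$, with a random $C$. We also have $|\mathcal I|\le|t-s|$, and $\min(|t-s|,N^{-2})\le N^{-1}|t-s|^{1/2}$. This proves the claim for large $|\xi|$. For bounded $|\xi|$ it follows from $|\mathcal I|\le|t-s|$. \qed

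\section{Existence of solutions of the NS and Euler equations}\label{Ex}

Fix a continuous path $B$. The spectral projectors of the Stokes operator commute with $G_t$. Hence the Galerkin approximations of
\[
\partial_t\tilde u-\nu\Pi\Delta\tilde u+G_t^{-1}\Pi(G_t\tilde u\cdot\nabla G_t\tilde u)=0
\]
satisfy the usual energy identity, and their time derivatives are bounded in $L^{4/3}(0,T;V')$. By the Aubin--Lions lemma, a subsequence converges in $L^2(0,T;H)\cap C_w([0,T];H)$. As $G_t$ is unitary, we can pass to the limit in \eqref{weak} and \eqref{energy}. This gives a Leray solution.

For the Euler equation we use the following special case of Theorem A of Kato and Lai \cite{KL}. The Sobolev spaces in it carry no divergence or boundary constraint.

\begin{lemma}\label{KL}
Let $\mathcal F:[0,T]\times H^4\to L^2$ be sequentially weakly continuous, and let it map $[0,T]\times H^5$ into $H^4$. Suppose that
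\[
\la f,\mathcal F(t,f)\ra_{H^4}\ge-\Theta(\|f\|_{H^4}^2)\qquad\text{for all }f\in H^5,
\]
where $\Theta\ge0$ is non-decreasing and locally Lipschitz. Let $f_0\in H^4$, and suppose that the solution of $\dot R=2\Theta(R)$, $R(0)=\|f_0\|^2_{H^4}$, exists on $[0,T]$. Then the problem $\partial_tf+\mathcal F(t,f)=0$, $f(0)=f_0$, has a solution $f\in C_w([0,T];H^4)$ with $\|f\|_{H^4}^2\le R$.
\end{lemma}

Following \cite{KL}, put $\Pi^\perp:=I-\Pi$ and
\[
\NN(f):=\Pi f\cdot\nabla f-\Pi^\perp(\Pi f\cdot\nabla\Pi f).
\]
The projector $\Pi$ is bounded on $H^s$ for every integer $s\geq0$. For $f,g\in H^4\cap H$ and $z\in H^5$, we have the standard estimates
\[
|\la f\cdot\nabla z,z\ra_{H^4}|\le C\|f\|_{H^4}\|z\|_{H^4}^2,\qquad\|\Pi^\perp(f\cdot\nabla g)\|_{H^4}\le C\|f\|_{H^4}\|g\|_{H^4}.
\]
The second holds because $\Pi^\perp(f\cdot\nabla g)=\nabla P$, where $\Delta P=\sum_{i,j}\partial_if_j\partial_jg_i\in H^3$ and $\partial_yP=0$ on $\partial D$. Consequently,
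\begin{equation}\label{Nest}
|\la z,\NN(g+z)-\NN(g)\ra_{H^4}|\le C(\|g\|_{H^5}+\|z\|_{H^4})\|z\|_{H^4}^2,\qquad g,z\in H^5.
\end{equation}

Now consider
\begin{equation}\label{Eext}
\partial_t\tilde U+G_t^{-1}\NN(G_t\tilde U)=0,\qquad\tilde U(0)=U_0\in H^4\cap H.
\end{equation}
The nonlinearity is sequentially weakly continuous, since $H^4$ embeds compactly in $H^3$ and $G_t$ is strongly continuous. We apply Lemma \ref{KL}, using \eqref{Nest} with $g=0$ and the unitarity of $G_t$. This gives a solution on $[0,c/\|U_0\|_{H^4}]$, with $c$ independent of $\alpha$ and $B$.

For any solution of \eqref{Eext} bounded in $H^4$, the function $U=G_t\tilde U$ satisfies
\[
\frac{\mathrm d}{\mathrm dt}\|\Pi^\perp U\|^2=-2\la\Pi U\cdot\nabla\Pi^\perp U,\Pi^\perp U\ra=0.
\]
So $U$ takes values in $H$ and $\NN(U)=\Pi(U\cdot\nabla U)$. Thus $U$ is a smooth solution of \eqref{E}. The difference $z$ of two smooth solutions satisfies $\frac{\mathrm d}{\mathrm dt}\|z\|^2\le2\|\nabla U\|_{L^\infty}\|z\|^2$, which gives uniqueness.

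\end{document}
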